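\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
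\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\RG}{R\Gamma_c}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title[The geometric circle method up to the square-root barrier]{The geometric circle method\\ up to the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the stable compactly supported cohomology of the space of polynomial curves on a degree $k$ affine hypersurface in $n>2k$ variables that is smooth, and smooth at infinity. The result holds in every characteristic, with one more variable if the characteristic divides $k$. It implies two conjectures of Browning and Sawin, and it is false for $n<2k$. Over $\CC$ we prove an integral comparison with continuous maps, for polynomial maps from $\AA^r$, as soon as $n>2k^r$. This threshold is within three of being optimal.
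\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a field and let $f\in K[x_1,\dots,x_n]$ have degree $k\geq 2$ and leading form $f_0$. We assume throughout that the hypersurfaces $X=\{f=0\}\subset\AA^n$ and $Z=\{f_0=0\}\subset\PP^{n-1}$ are smooth, and we fix a non-zero $P\in K^n$ with $f_0(P)=0$. This paper concerns the scheme $\Mor_{d,P}(\AA^1,X)$ of polynomial solutions $g=PT^d+\cdots$ of $f(g)=0$, which has expected dimension $d(n-k)$, and its analogue for polynomials in several variables.

For $d\geq k-1\geq 2$ and $n>2^k(k-1)$, Browning and Sawin \cite[Thm.~1.1]{BS} constructed a spectral sequence that computes $H_c^{2d(n-k)-j}$ of this scheme, with $\Ql$-coefficients, when
\begin{equation}\label{eq:BS}
j<4\left(\left\lfloor\frac d{k-1}\right\rfloor\left(\frac n{2^k}-k+1\right)-1\right).
\end{equation}
In characteristic $p$ they require that $p>k$ and that $\ell$ has even order modulo $p$. They conjectured that the spectral sequence degenerates in this range \cite[Conj.~1.3]{BS}, and that over $\CC$ it computes the homology of a space of continuous maps \cite[Conj.~7.1]{BS}, as in Segal's theorem \cite{Se}.

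The exponential number of variables comes from Weyl differencing, and it persists in the motivic circle method of Bilu and Browning \cite{BiB}. More is known about point counting. Pugin \cite{Pu} and Sawin \cite{Sa} replaced differencing by Katz's estimate \cite{Ka} in terms of a singular locus. In this way Hase-Liu has obtained asymptotic formulae over $\mathbb F_q(T)$, for $p>k$ and $q$ large, for smooth forms in more than $2k(k-1)$ variables \cite{HL1} and for Waring's problem with more than $2k$ summands \cite{HL2}.

Let $\PConf_e$ be the space of ordered $e$-tuples of distinct points of $\AA^1$, and let $\sgn$ be the sign character of the symmetric group $\mathfrak S_e$. Put $\nu=n-1$ if $\chr(K)$ divides $k$, and $\nu=n$ otherwise.

\begin{theorem}\label{t:curves}
Let $K$ be any field and let $\ell\neq\chr(K)$ be any prime. Assume that $d\geq k-1$ and $\nu>2k$. Then the vector space $H_c^{2d(n-k)-j}(\Mor_{d,P}(\AA^1,X)_{\overline K},\Ql)$ is isomorphic to
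\begin{equation}\label{eq:answer}
\bigoplus_{e\geq0}\left(H_c^{e(n-1)-j}(\PConf_e,\Ql)\otimes H_c^{n-1}(X_{\overline K},\Ql)^{\otimes e}\otimes\sgn^{n-1}\right)^{\mathfrak S_e}
\end{equation}
for every integer $j<\mu$, where
\begin{equation}\label{eq:mu1}
\mu=(\nu-2k)\left\lfloor\frac d{k-1}\right\rfloor-k(k-1).
\end{equation}
\end{theorem}

Our second result allows a source of any dimension $r\geq 1$. Give $\PP^r$ coordinates $T_0,\dots,T_r$, and put $H_\infty=\{T_0=0\}$ and $o=(0:1:0:\dots:0)$. Let $F(x,w)=w^kf(x/w)$. We define $\Mor_{d,P}(\AA^r,X)$ to be the scheme of sections $g$ of $\cO_{\PP^r}(d)^n$ such that
\begin{equation}\label{eq:def}
F(g,T_0^d)=0,\qquad g(o)=P,\qquad g\text{ has no zero on }H_\infty.
\end{equation}
These are the degree $d$ polynomial maps $\AA^r\to X$ which extend to morphisms between the projective closures, and in which $T_1^d$ has coefficient $P$. The expected dimension is
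\[
D=n\left(\binom{d+r}r-1\right)-\left(\binom{kd+r}r-1\right).
\]
When $K=\CC$, let $\Hom_{d,P}(\CC^r,X)$ be the space of continuous sections satisfying \eqref{eq:def}, with the uniform topology. For $r=1$ it is weakly equivalent to $\Omega^2X$.

\begin{theorem}\label{t:top}
Let $K=\CC$ and $n>2k^r$. There is a constant $C=C(n,k,r)$ with the following property. If
\begin{equation}\label{eq:mur}
\mu=\frac{n-2k^r}{2rk^r}\,d-C
\end{equation}
is positive, then $\Mor_{d,P}(\AA^r,X)$ is integral of dimension $D$. Moreover, cap product with its fundamental class, followed by pushforward, gives isomorphisms
\[
H_c^{2D-j}(\Mor_{d,P}(\AA^r,X),\ZZ)\xrightarrow{\ \sim\ }H_j(\Hom_{d,P}(\CC^r,X),\ZZ)\qquad(j<\mu).
\]
When $r=1$ one may take $\mu$ as in \eqref{eq:mu1}.
\end{theorem}

For $r\geq2$, comparisons of this type are known for projective and toric targets \cite{Au,Mo,MM}. For hypersurfaces, Browning and Yamagishi \cite{BY} (for $r=2$) and Mishra \cite{Mi} have shown that the space of degree $d$ maps $\PP^r\to Z$ is irreducible of the expected dimension if $n>2^k(k-1)\binom{kd+r-1}{r-1}$. An improvement of this range by Hase-Liu is announced in \cite{Mi}.

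\begin{cor}
Conjectures 1.3 and 7.1 of \cite{BS} are true.
\end{cor}

\begin{proof}
Let $t=\lfloor d/(k-1)\rfloor\geq1$. The quantity \eqref{eq:mu1} exceeds the right hand side of \eqref{eq:BS} by at least $t(n(1-2^{2-k})+2k-5)+4-k(k-1)$. This is positive when $k\geq3$ and $n>2^k(k-1)$. Now apply Theorems \ref{t:curves} and \ref{t:top}. The mapping space of \cite{BS} is compared with ours at the end of \S\ref{s:top}.
\end{proof}

\begin{remark}
The number of variables is essentially optimal. Let $X$ be the complex hypersurface $x_1^k+\dots+x_n^k=1$, and let $\zeta^k=-1$. Setting $x_1=1$ and $x_{2i+1}=\zeta x_{2i}$, with $x_n=0$ if $n$ is even, gives a linear space $\Pi\subset X$ of dimension $\lambda=\lfloor(n-1)/2\rfloor$. Take $P$ parallel to $\Pi$.

Suppose that $r=1$ and $4\leq n<2k$. The maps into $\Pi$ form an affine space of dimension $\lambda d\geq d(n-k)$. Hence $\Mor_{d,P}(\AA^1,X)$ has excess dimension, or is reducible, or has an affine space as its underlying variety. But \eqref{eq:answer} vanishes for $j<0$, is one-dimensional for $j=0$, and is non-zero for $j=n-3$. Thus the formula in Theorem \ref{t:curves} fails for some $j\leq n-3$, for every $d$.

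If $r\geq2$ and $2r+1\leq n\leq2k^r-3$, then $\lambda>n-k^r$. The maps into $\Pi$ form a family of dimension $\lambda(\binom{d+r}r-1)$, which exceeds $D$ for large $d$.

We do not settle the remaining cases over $\CC$, namely $n=2k$ for $r=1$, and $2k^r-2\leq n\leq2k^r$ for $r\geq 2$. Nor do we claim that the ranges of $j$ are optimal.
\end{remark}

The condition $n>2k^r$ is what square-root cancellation on the minor arcs would give. Individual exponential sums can be far larger than this, and the main point of the proof is a bound for the dimension of the set of frequencies at which they are. The second ingredient is a map from Vassiliev's resolution of a discriminant to the major arcs, which identifies their contribution without computing any differentials.

\section{Overview of the argument}\label{s:overview}

We may assume that $K$ is algebraically closed. The coefficient ring $\Lambda$ is either $\Ql$, in the \'etale topology, or $\ZZ$, in the classical topology over $\CC$. We omit Tate twists and usually omit pullbacks from the notation. When $r=1$ we keep the hypotheses of Theorem \ref{t:curves} and define $\mu$ by \eqref{eq:mu1}. When $r\geq2$ we take $K=\CC$ and $\Lambda=\ZZ$, put $\sigma=n-2k^r\geq1$, and define $\mu$ by \eqref{eq:mur}. In this case $C$ and $d$ are taken to be large, and implied constants depend only on $n,k,r$.

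Let $R_e$ be the space of forms of degree $e$ in $T_0,\dots,T_r$. Setting $T_0=1$, we also view it as the space of polynomials of degree at most $e$. The smoothness of $X$ and $Z$ says that
\begin{equation}\label{eq:smooth}
\nabla_xF\neq0\quad\text{on }\{F=0\}-\{0\}.
\end{equation}
Put
\[
V=\{g\in R_d^n:g(o)=P\},\qquad B=\{y\in R_{kd}:y(o)=0\},
\]
and define $c:V\to B$ by $c(g)=F(g,T_0^d)$. Write $N=\dim V$ and $b=\dim B$, so that $D=N-b$. Let $V^\circ\subset V$ be the open set of $g$ with no zero on $H_\infty$, which is all of $V$ if $r=1$. Our moduli space is $M=V^\circ\cap c^{-1}(0)$. We call a complex of $\Lambda$-modules \emph{$x$-small} if its cohomology vanishes in degrees greater than $2N-x$.

In place of the Artin--Schreier sheaf of \cite{BS} we use a kernel from the theory of the Radon and homogeneous Fourier transforms \cite{Br,La}, which makes sense over any base. Let $\cJ$ be the derived direct image of $\Lambda$ from the open set $\alpha(y)\neq0$ of $B\times\PP B^*$, and let $\pi$ be the projection to $B$. The stalks of $\cJ$ lie in degrees $0$ and $1$. For a closed cone $A\subset B^*$, put $\cP_A=R\pi_*(\cJ|_{B\times\PP A})$, and let $\cK_A$ be the fibre of $\Lambda\to\cP_A$. The next result replaces the orthogonality of characters.

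\begin{lemma}\label{l:orth}
Let $L\subset B^*$ be a linear subspace. Then $\cP_L$ is the derived direct image of $\Lambda$ from $B-L^\perp$, and $\cK_L=\Lambda_{L^\perp}[-2\dim L]$. For $L'\subset L$, the map $\cK_L\to\cK_{L'}$ is the Gysin map.
\end{lemma}

\begin{proof}
The divisor $\alpha(y)=0$ is smooth over $\PP B^*$, so the formation of $\cJ$ commutes with restriction to $\PP L$. The complement of this divisor in $B\times\PP L$ is an affine bundle over $B-L^\perp$, compatibly with inclusions of subspaces. This proves the first assertion, and the rest is purity.
\end{proof}

In particular $\RG(V^\circ,\cK_{B^*})=\RG(M,\Lambda)[-2b]$. For any $A$ there is a triangle
\begin{equation}\label{eq:tri}
\cN\to\cK_{B^*}\to\cK_A,\qquad\cN=R\pi_!\left(\cJ|_{B\times(\PP B^*-\PP A)}\right)[-1].
\end{equation}

The \emph{rank} of a form on a vector space will mean the codimension of the cone on which its first derivatives vanish. Let $\varrho(\alpha)$ be the rank of the form $h\mapsto\alpha(f_0(h))$ on $\{h\in R_d^n:h(o)=0\}$. This form is the degree $k$ part of $\alpha\circ c$. We shall use the fact that
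\begin{equation}\label{eq:restrict}
\text{restriction to a subspace of codimension $e$ lowers rank by at most $2e$.}
\end{equation}
Indeed, $e$ further homogeneous equations cut the critical cone of the restriction down to a subset of the original critical cone.

Call a finite subscheme $Y\subset\PP^r$ \emph{pointed} if it contains $o$, and let $L_Y\subset B^*$ be the annihilator of the forms vanishing on $Y$. Recall that a scheme of length at most $e+1$ imposes independent conditions on $R_e$.

\begin{definition}[Major arcs]
If $r=1$, put $m=d$ and let $A$ be the union of the $L_Y$ over pointed $Y$ of length at most $d+1$. If $r\geq2$, put $m=\lfloor d/k^r\rfloor$ and $A=\{\alpha:\varrho(\alpha)<n(m+1)\}$.
\end{definition}

In both cases $A$ is a closed cone. For $r=1$ these are the major arcs of \cite{BS}, described by subschemes as in \cite{HL1}. The following result, proved in \S\ref{s:algebra}, is the source of our threshold.

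\begin{prop}\label{p:rank}
Let $s\geq0$ be an integer.
\begin{enumerate}
\item If $r=1$, then $\dim\{\alpha:\varrho(\alpha)<\nu(s+1)\}\leq ks+k(k-1)/2$. Moreover, $\varrho(\alpha)\geq\nu\lfloor d/(k-1)\rfloor$ for $\alpha\notin A$.
\item If $r\geq2$, then $\dim\{\alpha:\varrho(\alpha)<n(s+1)\}\leq k^r(s+2)(1+O(1/d))$. Moreover, each $\alpha\in A$ lies in $L_Y$ for a pointed $Y$ of length at most $d+1-m$.
\end{enumerate}
\end{prop}

In particular $\dim A\leq k^rm+O(1)$ when $r\geq2$. In \S\ref{s:minor} we deduce the minor arc estimate.

\begin{prop}\label{p:minor}
The complex $\RG(V^\circ,\cN)$ is $\mu$-small.
\end{prop}

The major arcs are described by the next two results, proved in \S\ref{s:top} and \S\ref{s:major} respectively. Over $\CC$, let $[M]\in H^{2b}(V^\circ,V^\circ-M)=H_{2D}^{\mathrm{BM}}(M)$ be the pullback under $c$ of the Thom class of $0\in B$. It is the fundamental class of the scheme $M$ whenever $\dim M=D$.

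\begin{prop}\label{p:major}
Let $K=\CC$ and $\Lambda=\ZZ$. For $j<\mu$ there is an isomorphism
\[
H_c^{2N-j}(V^\circ,\cK_A)\cong H_j(\Hom_{d,P}(\CC^r,X),\ZZ),
\]
under which the map from $H_c^{2D-j}(M,\ZZ)$ becomes cap product with $[M]$ followed by pushforward. If $\mu>0$ then $\Hom_{d,P}(\CC^r,X)$ is connected. If $r=1$ then it is weakly equivalent to $\Omega^2X$, and $X$ is homotopy equivalent to a wedge of $(n-1)$-spheres.
\end{prop}

\begin{prop}\label{p:lift}
Let $r=1$ and $\Lambda=\Ql$. There is a pair $(f,P)$ over $\CC$, with the same $n$ and $k$, for which the groups $H_c^i(V,\cK_A)$ and the spaces \eqref{eq:answer} have the same dimensions as they do over $K$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:top}]
By \eqref{eq:tri} and Propositions \ref{p:minor} and \ref{p:major}, cap product with $[M]$ induces the stated isomorphisms for $j<\mu$. Taking $j<0$ gives $\dim M\leq D$. Thus $M$ is a local complete intersection of pure dimension $D$, with fundamental class $[M]$. Taking $j=0$ shows that $M$ has exactly one irreducible component, of multiplicity one. Being Cohen--Macaulay, $M$ is therefore integral.
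\end{proof}

\begin{proof}[Proof of Theorem \ref{t:curves}]
By Proposition \ref{p:minor}, the group in question is $H_c^{2N-j}(V,\cK_A)$. By Proposition \ref{p:lift} we may compare its dimension with that of \eqref{eq:answer} over $\CC$, where $\mu$ is no smaller. By Proposition \ref{p:major} this dimension is that of $H_j(\Omega^2X,\QQ)$. Now $X$ is equivalent to the double suspension of a wedge of $(n-3)$-spheres, so Snaith's splitting \cite{Sn} gives
\[
H_j(\Omega^2X,\QQ)\cong\bigoplus_{e\geq0}\left(H_{j-e(n-3)}(\PConf_e,\QQ)\otimes H_{n-1}(X,\QQ)^{\otimes e}\otimes\sgn^{n-3}\right)^{\mathfrak S_e}.
\]
Poincar\'e duality on $\PConf_e$ and $X$ turns this into \eqref{eq:answer}.
\end{proof}

\section{Truncated resolutions}\label{s:res}

We recall a construction of Vassiliev \cite{Va}, in the truncated form due to Mostovoy \cite{Mo}. It will serve both to compare with continuous maps and, when $r\geq2$, to sieve out zeros on $H_\infty$. In this section $K=\CC$, and \emph{tame} means globally subanalytic.

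Let $\EE$ be the total space of $\cO(d)^n$ over $\PP^r(\CC)$, and let $\Theta\subset\EE$ be closed and tame. Let $Q$ be a tame locally closed subset of a finite-dimensional real affine space of continuous semi-algebraic sections of $\EE$. Write $Q^\Theta$ for the open set of $g\in Q$ that miss $\Theta$, and put
\[
Q^{(e)}=\{(g,S):g\in Q,\ S\subset g^{-1}(\Theta),\ \#S=e\}.
\]
Let $\cR_e$ be the space of pairs $(g,\tau)$, where $g\in Q$ and $\tau$ is a probability measure supported on at most $e$ points of $g^{-1}(\Theta)$. Taking finitely many moments of $\tau$ as coordinates makes $\cR_e$ a tame space, and the projection $p_e:\cR_e\to Q$ is proper.

Let $\cT_e$ be the fibre of $\ZZ\to Rp_{e*}\ZZ$, so that $\cT_0=\ZZ$. The space $\cR_e-\cR_{e-1}$ is a bundle of open $(e-1)$-simplices over $Q^{(e)}$. Hence the fibre of $\cT_e\to\cT_{e-1}$ is the direct image with compact supports of $\sgn[-e]$ from $Q^{(e)}$. We call it the \emph{$e$th layer}. Let $\cE_e$ be the cone of the natural map $\ZZ_{Q^\Theta}\to\cT_e$, whose source is the extension by zero.

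\begin{lemma}\label{l:trunc}
Let $e\geq1$ and let $\cF$ be a bounded complex on $Q$ with stalks in degrees at most $a$. Then $H_c^i(Q,\cE_e\otimes\cF)=0$ for $i>a+e+\dim_\RR Q^{(e)}$.
\end{lemma}

\begin{proof}
The complex $\cE_e$ is the fibre of $\ZZ_{Q-Q^\Theta}\to Rp_{e*}\ZZ$. If $1\leq\#g^{-1}(\Theta)\leq e$, then $p_e^{-1}(g)$ is a simplex. Stratifying $Q$, we need therefore only consider strata $Q'$ on which $\#g^{-1}(\Theta)>e$. Such a stratum contributes the fibre of $\RG(Q',\cF)\to\RG(p_e^{-1}Q',\cF)$. Both $Q'$ and $p_e^{-1}Q'$ are images of a bundle of closed $(e-1)$-simplices over part of $Q^{(e)}$, so they have dimension at most $e-1+\dim_\RR Q^{(e)}$.
\end{proof}

In \S\S\ref{s:major}--\ref{s:minor} we take $\Theta$ to be the zero section over $H_\infty$, so that $V^\Theta=V^\circ$. For $e\leq d$, the space $V^{(e)}$ is then a bundle over the unordered configuration space $\Conf_e(H_\infty-\{o\})$. Its fibres $V_S=\{g\in V:g|_S=0\}$ are affine subspaces of codimension $ne$, whence
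\begin{equation}\label{eq:sieve}
\dim_\RR V^{(e)}\leq2N-(2n-2r+2)e.
\end{equation}

\section{The geometric major arcs}\label{s:major}

Two pointed schemes $Y,Y'$ of length at most $d+1$ have a union of length at most $kd+1$, and so $L_Y\cap L_{Y'}=L_{Y\cap Y'}$. Thus each $\alpha\in A$ has a \emph{denominator} $Y_\alpha$, the smallest such scheme with $\alpha\in L_{Y_\alpha}$.

\begin{lemma}\label{l:denom}
Let $Y$ be the denominator of an element of $A$. Let $S$ be its support, with $o$ omitted if $Y$ is reduced at $o$. For each $z\in S$ there is a unique subscheme $Y_z\subset Y$ of colength one that differs from $Y$ at $z$. The elements of $A$ with denominator $Y$ are precisely those of
\[
L_Y^\circ=L_Y-\bigcup_{z\in S}L_{Y_z}.
\]
The reduced denominators are the schemes $S\sqcup\{o\}$ with $\#S\leq m$.
\end{lemma}

\begin{proof}
Trivialise $\cO(1)$ on $Y$ and let $\mathfrak m\subset\cO(Y)$ be the ideal of $o$, so that $L_Y=\mathfrak m^*$. A functional lies in no smaller $L_{Y'}$ if and only if it kills no non-zero ideal contained in $\mathfrak m$. Since such a functional exists, the socle of $\cO_{Y,z}$ is a line for each $z\in S$. This line defines $Y_z$. Every non-zero ideal in $\mathfrak m$ contains one of these lines, so the functionals in question form $L_Y^\circ$. This proves the lemma for $r=1$.

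Let $r\geq 2$ and $\alpha\in L_Y^\circ$. The forms in $R_d$ vanishing at $o$ surject onto $\mathfrak m$. Hence $h$ is a critical point of $\alpha(f_0(h))$ if and only if $\mathfrak m\nabla f_0(h)=0$ in $\cO(Y)^n$. Thus $\varrho(\alpha)$ depends only on $Y$, and it equals $n\#S$ if $Y$ is reduced. The remaining assertions follow.
\end{proof}

For a given length, the spaces $\PP L_Y$ form a projective bundle over a closed subscheme of the Hilbert scheme. Hence $\PP A$ is filtered by closed subsets according to the length of $Y_\alpha$. Over the corresponding stratum, the map from the projective bundle is proper and bijective on geometric points, and so it is a universal homeomorphism. By excision and proper base change we may therefore study the major arcs one denominator at a time.

Let $J_Y$ be the space of sections of $\cO(d)^n$ over $Y$ that take the value $P$ at $o$ and are non-zero at each point of $Y\cap H_\infty$. On $V^\circ$, the complex $\cP_Y^\circ=R\pi_!(\cJ|_{B\times\PP L_Y^\circ})$ is pulled back from $J_Y$, as are the $\cK_{L_{Y'}}$ for pointed $Y'\subset Y$. The next result is the counterpart of the stationary phase arguments of \cite[\S3]{BS}.

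\begin{lemma}\label{l:nonred}
If $Y$ is not reduced, then $\RG(J_Y,\cP_Y^\circ)=0$.
\end{lemma}

\begin{proof}
For pointed $Y'\subset Y$, let $M_{Y'}\subset J_Y$ be the locus where $F(g,T_0^d)$ vanishes on $Y'$. By \eqref{eq:smooth} it is cut out transversally. Lemma \ref{l:orth} and Poincar\'e duality identify $\RG(J_Y,\cK_{L_{Y'}})$ with the homology of $M_{Y'}$, up to a fixed shift and compatibly with inclusions.

Choose a point $z$ at which $Y$ is not reduced. Suppose that $Y'$ agrees with $Y$ at $z$, and put $Y''=Y'\cap Y_z$. Then $M_{Y'}\subset M_{Y''}$ are products over the points of $Y$, differing only in the factor at $z$. Since $z\in Y''$, \eqref{eq:smooth} shows that both factors are towers of affine bundles over the same variety of possible values $g(z)$. Thus the inclusion is a homology isomorphism, and $\PP L_{Y'}-\PP L_{Y''}$ contributes nothing to $\RG(J_Y,-)$. Inclusion--exclusion over the hyperplanes $L_{Y_{z'}}$ with $z'\neq z$ completes the proof.
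\end{proof}

We now pass from $J_Y$ back to $V^\circ$.

\begin{lemma}\label{l:equi}
Let $\cC$ be a bounded complex on $J_Y$ with stalks in degrees at most $a$, such that $\RG(J_Y,\cC)=0$. Then $\RG(V^\circ,\cC)$ vanishes if $r=1$, and is $((2n-2r+1)m-a-1)$-small if $r\geq2$.
\end{lemma}

\begin{proof}
If $r=1$ then $V\to J_Y$ is an affine bundle. Let $r\geq2$ and let $Q\subset V$ be the preimage of $J_Y$, so that $Q^\Theta=V^\circ$. The length of $Y$ is at most $d+1-m$. Hence, for $e\leq m$, the space $Q^{(e)}$ is an affine bundle over $J_Y\times\Conf_e(H_\infty-Y)$. Applying the K\"unneth formula to each layer gives $\RG(Q,\cT_m\otimes\cC)=0$. Therefore $\RG(V^\circ,\cC)=\RG(Q,\cE_m\otimes\cC)[-1]$, and we apply Lemma \ref{l:trunc} and \eqref{eq:sieve}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lift}]
In characteristic zero we descend to a finitely generated field and embed it in $\CC$. In positive characteristic, lift $f$ to the Witt ring $W(K)$, and lift $P$ by Hensel's lemma. Condition \eqref{eq:smooth} persists. The complex $\cK_A$ is defined over $W(K)$, compatibly with base change, and it is enough to show that all the cohomology groups concerned are lisse over $W(K)$.

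This holds for $X$, by smooth and proper base change for $\overline X$ and $Z$. It holds for $\PConf_e$, by inclusion--exclusion over the diagonals. This deals with \eqref{eq:answer}.

By Lemmas \ref{l:nonred} and \ref{l:equi}, non-reduced denominators contribute nothing to $\RG(V,\cK_A)$ on either geometric fibre. The contribution of the reduced denominators of length $e+1$ is a direct summand of its analogue over $\PConf_e$. By inclusion--exclusion and Lemma \ref{l:orth}, the latter is an iterated extension of shifts of the compactly supported cohomology of the schemes
\[
\{(g,z_1,\dots,z_e):g(z_i)\in X\text{ for }i\in I\}\cong\PConf_e\times X^I\times\AA^{N-n\#I},
\]
where $I\subset\{1,\dots,e\}$. These have lisse cohomology by the K\"unneth formula.
\end{proof}

\section{The geometric minor arcs: geometry}\label{s:minor}

We begin with the version of Katz's vanishing theorem \cite{Ka} that suits our kernel. It needs no hypothesis on the characteristic.

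\begin{lemma}\label{l:katz}
Let $G$ be a polynomial of degree at most $k$ on $\AA^a$, whose degree $k$ part $G_0$ has rank $\varrho$. Let $\cG=G^*R\iota_*\Lambda$, where $\iota:\AA^1-\{0\}\to\AA^1$. Then $H_c^i(\AA^a,\cG)=0$ for $i>2a-\varrho+1$.
\end{lemma}

\begin{proof}
This is trivial if $\varrho=0$. Otherwise, fibre $\AA^a$ by the translates of a general subspace of dimension $\varrho$. By Bertini's theorem and the Leray spectral sequence, it suffices to prove vanishing for $i>a+1$ when $G_0$ defines a smooth hypersurface $Z'$ in the hyperplane at infinity $\PP^{a-1}\subset\PP^a$.

The cohomology sheaves of $\cG$ are $\Lambda$ in degree $0$ and $\Lambda_{\{G=0\}}$ in degree $1$. Artin vanishing therefore gives $H^i(\AA^a,\cG)=0$ for $i>a$. Near $\PP^{a-1}$, the derived direct image of $\cG$ on $\PP^a$ is that of $\Lambda$ from the complement of two smooth transverse divisors. Its cohomology along $\PP^{a-1}$ is thus an extension of $R\Gamma(\PP^{a-1}-Z',\Lambda)[-1]$ by $R\Gamma(\PP^{a-1}-Z',\Lambda)$. This vanishes above degree $a$, since $\PP^{a-1}-Z'$ is affine. As it is the cone of $\RG(\AA^a,\cG)\to R\Gamma(\AA^a,\cG)$, the lemma follows.
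\end{proof}

Let $V'\subset V$ be an affine subspace of codimension $e$, and let $\cJ_\alpha$ be the restriction of $\cJ$ to $B\times\{[\alpha]\}$. Lemma \ref{l:katz} and \eqref{eq:restrict} show that
\begin{equation}\label{eq:point}
\RG(V',\cJ_\alpha)\text{ is $(\max\{2e,\varrho(\alpha)\}-1)$-small.}
\end{equation}
Stratify the minor arcs by $s=\lfloor\varrho(\alpha)/\nu\rfloor$. A stratum whose affine cone has dimension $w$ makes a $(\nu s-2w)$-small contribution to $\RG(V',\cN)$. By Proposition \ref{p:rank}, it follows that
\begin{equation}\label{eq:minor}
\RG(V',\cN)\text{ is }
\begin{cases}
\text{$\mu$-small}&\text{if }r=1,\\
\text{$(\sigma m-O(1))$-small}&\text{if }r\geq2.
\end{cases}
\end{equation}
Taking $V'=V$ proves Proposition \ref{p:minor} for $r=1$. For the rest of this section $r\geq2$, and our task is to remove the sections with a zero on $H_\infty$.

\begin{lemma}\label{l:layers}
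Let $0\leq e\leq m$. Then $\RG(V^{(e)},\cN)$ is $(\sigma m-(2r-2)e-O(1))$-small, and $\RG(V^{(e)},\cK_A)$ is $(2\sigma e-O(1))$-small. The same holds after twisting by $\sgn$.
\end{lemma}

\begin{proof}
All our estimates will be made on the fibres $V_S$, so the twist is irrelevant. The first assertion follows from \eqref{eq:minor}. For the second, \eqref{eq:sieve} deals with the constant sheaf, and it remains to treat $\cP_A$.

Partition the pairs $(S,[\alpha])$ according to $s=\lfloor\varrho(\alpha)/n\rfloor\leq m$ and $e_1=\#(S\cap Y_\alpha)$. By Proposition \ref{p:rank}, each part has complex dimension at most $k^rs+(r-1)(e-e_1)+O(1)$. Since $S\cup Y_\alpha$ imposes independent conditions on $R_d$, the spaces $V_S$ and $V_{S\cap Y_\alpha}$ have the same image under restriction to $Y_\alpha$. Hence
\[
\RG(V_S,\cJ_\alpha)=\RG(V_{S\cap Y_\alpha},\cJ_\alpha)[2n(e-e_1)].
\]
By \eqref{eq:point}, the contribution of this part is $(x-O(1))$-small, where
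\[
x=(2n-2r+2)(e-e_1)+n\max\{2e_1,s\}-2k^rs\geq2\sigma e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:minor} for $r\geq2$]
Put $e=\lfloor m/2r\rfloor$. Call a complex on $V$ \emph{negligible} if its compactly supported cohomology is $(\sigma m/2r-O(1))$-small. Since $\sigma\geq1$, we have
\[
\min\{\sigma m-(2r-1)e,\ (2\sigma-1)e\}\geq\sigma m/2r-O(1).
\]
Applying Lemma \ref{l:layers} to each layer shows that $\cT_e\otimes\cN$ is negligible. It therefore suffices to treat $\cE_e\otimes\cN$, and so, by \eqref{eq:tri}, to treat $\cE_e\otimes\cK_A$ and $\cE_e\otimes\cK_{B^*}$.

The stalks of $\cK_A$ lie in degrees at most $2\dim A\leq2k^rm+O(1)$. As $2n-2r+1-2k^r\geq\sigma$, Lemma \ref{l:trunc} and \eqref{eq:sieve} show that $\cE_m\otimes\cK_A$ is negligible. The cone of $\cE_m\to\cE_e$ is built from the layers with index in $(e,m]$. By Lemma \ref{l:layers}, their tensor products with $\cK_A$ are negligible. Hence so is $\cE_e\otimes\cK_A$.

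Finally, let $Q=c^{-1}(0)\subset V$, so that $\RG(V^{(e)},\cK_{B^*})=\RG(Q^{(e)},\ZZ)[-2b]$. A non-empty complex variety has non-zero compactly supported cohomology in its real dimension. Thus \eqref{eq:tri} and Lemma \ref{l:layers} give
\[
2b+e+\dim_\RR Q^{(e)}\leq2N-\sigma m/2r+O(1).
\]
Lemma \ref{l:trunc}, applied to $Q$, now shows that $\cE_e\otimes\cK_{B^*}$ is negligible.
\end{proof}

\section{The geometric minor arcs: algebra}\label{s:algebra}

In this section we prove Proposition \ref{p:rank}. Choose a subspace $U\subset K^n$ of dimension $\nu$, and a $\nu$-tuple $\phi$ of linear combinations of the derivatives $\partial_if_0$, such that $\phi$ has no non-trivial zero on $U$. If $\chr(K)\nmid k$, Euler's identity lets us take $\phi=\nabla f_0$. Otherwise, the critical cone of $f_0$ meets $f_0=0$ only at the origin, so it has dimension at most one and general choices of $U$ and $\phi$ work.

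Fix $e\geq0$ and $l\geq ke$, and view the spaces $R_i$ as spaces of polynomials. For $\alpha\in R_l^*$, put
\[
\Sigma_\alpha=\{h\in R_e^n:\alpha(v\,\partial_if_0(h))=0\text{ for all $v\in R_e$ and all $i$}\}.
\]
Let $W_s$ be the closed cone of $\alpha$ with $\codim\Sigma_\alpha<\nu(s+1)$. Since $\Sigma_\alpha$ is a cone,
\begin{equation}\label{eq:meet}
\Sigma_\alpha\cap(U\otimes R')\neq\{0\}
\end{equation}
whenever $\alpha\in W_s$ and $R'\subset R_e$ has dimension $s+1$.

Write each exponent $u\in\ZZ_{\geq0}^r$ as $u=ki+\rho$ with $\rho\in\{0,\dots,k-1\}^r$. Call $u$ \emph{good} if $|i+\rho|\leq e$, and \emph{bad} otherwise, where $|\cdot|$ is the sum of the coordinates. Hase-Liu \cite{HL1} uses quadratic weights to degenerate $\Sigma_\alpha$ for a fixed $\alpha$. In the next lemma we weight the coordinates of $\alpha$ as well, and degenerate $W_s$ itself.

\begin{lemma}\label{l:grob}
Let $l'\leq l$. The image of $W_s$ in $R_{l'}^*$ has dimension at most $k^rs$ plus the number of bad exponents $u$ with $|u|\leq l'$.
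\end{lemma}

\begin{proof}
Use the coordinates $\alpha_u=\alpha(T^u)$. Fix $\rho$, and let $I$ be a set of $s+1$ exponents $i$ for which $ki+\rho$ is good and $|ki+\rho|\leq l'$. Consider the square system
\begin{equation}\label{eq:system}
\alpha\left(T^{j+\rho}\,\phi\Big(\sum_{i\in I}a_iT^i\Big)\right)=0\qquad(j\in I)
\end{equation}
of forms of degree $k-1$ in the unknowns $a_i\in U$. A term of the $j$th equation involves $a_{i_1},\dots,a_{i_{k-1}}$ and $\alpha_u$, where $u=i_1+\dots+i_k+\rho$ and $i_k=j$. Thus $u$ is the average of the vectors $ki_t+\rho$, and in particular $|u|\leq l'$. The resultant of \eqref{eq:system} is therefore a polynomial on $R_{l'}^*$. By \eqref{eq:meet} it vanishes on the image of $W_s$.

Let $\|\cdot\|$ be the Euclidean norm. Substitute
\[
\alpha_u\mapsto\lambda^{-k\|u\|^2}\alpha_u,\qquad a_i\mapsto\lambda^{\|ki+\rho\|^2}a_i,
\]
and multiply the $j$th equation by $\lambda^{\|kj+\rho\|^2}$. The term above is multiplied by $\lambda$ to the power
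\[
\sum_{t=1}^k\|ki_t+\rho\|^2-k\|u\|^2.
\]
By strict convexity this is non-negative, and it vanishes exactly when $i_1=\dots=i_k$. At $\lambda=0$ the system becomes $\alpha_{kj+\rho}\phi(a_j)=0$ for $j\in I$. The resultant of this system is a non-zero multiple of a positive power of $\prod_{j\in I}\alpha_{kj+\rho}$. Rescaling the unknowns and equations only multiplies the resultant by a power of $\lambda$. Hence this monomial is the initial form of the resultant of \eqref{eq:system}, when $\alpha_u$ has weight $\|u\|^2$.

Now pass to the initial ideal of the closure of the image of $W_s$, which preserves dimension \cite[Thm.~15.17]{Ei}. We have shown that at a zero of this ideal, at most $s$ good coordinates in each residue class modulo $k$ are non-zero. There are $k^r$ classes, and the lemma follows.
\end{proof}

The pointwise assertions of Proposition \ref{p:rank} are variants of the codimension bound in \cite{HL1}, which treats $r=1$ and $\chr(K)>k$.

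\begin{proof}[Proof of Proposition \ref{p:rank}(1)]
Take $e=d-1$ and $l=l'=kd-1$. Then $R_l=B$ and $\varrho(\alpha)=\codim\Sigma_\alpha$. The residue class $\rho$ contains at most $\rho$ bad exponents, so Lemma \ref{l:grob} gives the dimension bound.

Put $s=\lfloor d/(k-1)\rfloor-1$ and $q=(k-1)s\leq d-k+1$. We must show that any $\alpha\in W_s$ lies in $A$. We return to binary forms, which act on functionals by $(u\beta)(v)=\beta(uv)$, and put $\beta=T_0^{k-1}\alpha\in R_{k(d-1)}^*$. We claim that $u^{k-1}\beta$ is killed by a non-zero form of degree $q$, for every non-zero form $u$ of degree at most $d-1-s$.

If $\deg u=d-1-s$, apply \eqref{eq:meet} with $R'=uR_s$. This gives a non-zero $h\in U\otimes R_s$ such that each $\partial_if_0(h)$ kills $u^{k-1}\beta$, and one of these forms is non-zero.

We continue by descending induction on $\deg u$. Suppose that $\deg u<d-1-s$ and $\gamma=u^{k-1}\beta\neq0$. Then $\gamma\in R_t^*$ with $t\geq d+k-2+q$. Its annihilator is a Gorenstein ideal of codimension two. It is therefore generated by two forms $h_1,h_2$, with $\deg h_1\leq\deg h_2$ and $\deg h_1+\deg h_2=t+2$. Choose a linear form $v$ not dividing $h_1$. By induction, $pv^{k-1}$ kills $\gamma$ for some non-zero $p\in R_q$. Thus $\deg h_1\leq q+k-1$, whence $\deg h_2\geq d+1>q+k-1$. It follows that $h_1$ divides $pv^{k-1}$, and hence divides $p$. This proves the claim.

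Taking $u=1$, we obtain a non-zero $p\in R_q$ such that $\alpha$ kills all multiples of $T_0^kp$ in $B=T_0R_{kd-1}$. The form $T_0^kp$ defines a pointed scheme of length $q+k\leq d+1$, so $\alpha\in A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rank}(2)]
Take $e=d$ and $l=kd$. If $\alpha\in B^*$ has $\varrho(\alpha)<n(s+1)$, then any extension of $\alpha$ to $R_{kd}$ lies in $W_{s+2}$, by \eqref{eq:restrict}. It therefore suffices to study the cones $W_s$. These are invariant under $\mathrm{GL}_{r+1}$, as are their irreducible components.

Let $l'=kd-r(k-1)^2$, so that every exponent of degree at most $l'$ is good. Let $q:R_l^*\to R_{l'}^*$ be the restriction, and put $\theta=\dim R_{l'}/\dim R_l=1-O(1/d)$. For a subspace $L\subset R_l^*$, define
\[
\psi(L)=\dim q(\gamma L)-\theta\dim L,
\]
with $\gamma\in\mathrm{GL}_{r+1}$ general. Then $\psi(L+L')+\psi(L\cap L')\leq\psi(L)+\psi(L')$. Hence the sum of all the subspaces minimising $\psi$ also minimises it. This sum is invariant and $R_l^*$ is irreducible, so it is $0$ or $R_l^*$. As $\psi$ vanishes on both, we have $\psi\geq0$. Apply this to the tangent space at a smooth point of a component $W$ of $W_s$. All its translates are again such tangent spaces, so $\theta\dim W\leq\dim q(W)\leq k^rs$, by Lemma \ref{l:grob}. This proves the dimension bound.

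Now let $\alpha\in W_s$, and let $I$ be the kernel of the catalecticant map $R_{(k-1)d}\to R_d^*$ given by $p\mapsto p\alpha$. We claim that $\codim I\leq(k-1)^rs$. Fix a monomial order in which $T_0$ is the smallest variable. After a general change of coordinates, the initial space of $I$ is strongly stable \cite[Thms.~15.20 and 15.23]{Ei}. On setting $T_0=1$, the monomials outside it thus form a set closed under division.

If there were more than $(k-1)^rs$ of them, rounding exponents down to multiples of $k-1$ would give $s+1$ of them of the shape $T^{(k-1)i}$. Let $R'$ be the span of the corresponding $T^i$. For non-zero $h\in(R')^n$ with leading term $a_iT^i$, we have $\nabla f_0(a_i)\neq 0$. So some component of $\nabla f_0(h)$ has leading monomial $T^{(k-1)i}$, and does not lie in $I$. This contradicts \eqref{eq:meet}, and proves the claim.

Buczy\'nska and Buczy\'nski \cite[Thms.~1.5 and 1.6]{BB} have shown that if $\alpha\in R_l^*$ has $i$th catalecticant of rank at most $t$, where $t\leq i\leq l-t$, then $\alpha$ kills the ideal of a finite scheme of length at most $t$. We apply this with $i=d$, $s=m+2$ and $t=(k-1)^r(m+2)$. Since $(k-1)^r+1<k^r$, we have $t\leq d-m$ for large $d$. Adjoining $o$ gives the required pointed scheme.
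\end{proof}

\section{Topological interpretation}\label{s:top}

It remains to prove Proposition \ref{p:major}, so let $K=\CC$ and $\Lambda=\ZZ$. We first replace the equation $F=0$ by the condition of missing a subset of high codimension.

\begin{lemma}\label{l:retract}
There is a closed tame $\CC^*$-invariant set $\Gamma\subset\CC^{n+1}$, meeting $\{F=0\}$ only at the origin, with the following properties.
\begin{enumerate}
\item Its fibre $\Gamma_w\subset\CC^n$ has real dimension at most $n$ if $w\neq0$, and at most $n+1$ if $w=0$.
\item There is a $\CC^*$-equivariant strong deformation retraction of $\CC^{n+1}-\Gamma$ onto $\{F=0\}-\{0\}$ that preserves $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $F=x_1^k+\dots+x_n^k+w^k$. Let $\Gamma$ be the set where $x_1^k,\dots,x_n^k,w^k$ lie on a common closed ray from the origin. Then (1) is clear. Given a point with $F\neq0$, put $\theta=F/|F|$ and $y_i=x_i^k$, and follow the flow
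\[
\dot y_i=-\theta|y_i|,\qquad\dot w=0.
\]
It preserves the vanishing or non-vanishing of each $y_i$, so it lifts continuously to the $x_i$. It commutes with $\CC^*$. Until $F$ vanishes, the argument of $F$ is constant and $|F|$ decreases at the rate $\sum|y_i|$.

If $F$ never vanishes, then each $|y_i|$ is integrable. Hence $y_i\to0$, so that $y_i(0)=\theta\int_0^\infty|y_i|\,dt$ and $w^k=\lim F$ lie in $\theta\RR_{\geq0}$. The starting point then lies in $\Gamma$. Conversely, on $\Gamma-\{0\}$ we have $y_i(t)=e^{-t}y_i(0)$, and $F$ never vanishes. Thus trajectories starting outside $\Gamma$ reach $\{F=0\}-\{0\}$ without meeting $\Gamma$. Since $\sum|y_i|>0$ on this set, the time taken is continuous and tends to zero as the starting point approaches the set. This gives (2).

The forms satisfying \eqref{eq:smooth} make up a Zariski open set. Hence any of them can be joined to the Fermat form by a piecewise linear path $F_t$ within this set. The vector field
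\[
\dot x=-\frac{(\partial_tF_t)\,\overline{\nabla_xF_t}}{\|\nabla_xF_t\|^2+|F_t|^2/\|(x,w)\|^2},\qquad\dot w=0,
\]
is real analytic on $\CC^{n+1}-\{0\}$, commutes with $\CC^*$, and is tangent to the family $\{F_t=0\}$. Its flow is a tame homeomorphism, which carries the construction over to $F$.
\end{proof}

The proof also shows that $X$ is homeomorphic to the affine Fermat hypersurface. By Pham \cite{Ph}, this is homotopy equivalent to a wedge of $(n-1)$-spheres.

From now on we apply \S\ref{s:res} with
\[
\Theta=\{(z,x)\in\EE:(x,T_0^d(z))\in\Gamma\}.
\]
This has real dimension at most $n+2r$, and $M\subset V^\Theta\subset V^\circ$. Let $\cS$ be the space of continuous sections of $\EE$ with $g(o)=P$, and let $\cS^\Theta$ be the open subset of those missing $\Theta$. By Lemma \ref{l:retract}, $\Hom_{d,P}(\CC^r,X)$ is a deformation retract of $\cS^\Theta$.

\begin{lemma}\label{l:vass}
For $j<(n-2r-1)m-1$, and in particular for $j<\mu$, the natural maps
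\[
H_j(\cS^\Theta)\longleftarrow H_j(V^\Theta)=H_c^{2N-j}(V^\Theta)\longrightarrow H_c^{2N-j}(V^\circ,\cT_m)
\]
are isomorphisms. Moreover, $V^\Theta$ is connected.
\end{lemma}

\begin{proof}
Let $V\subset E\subset\cS$, where $E$ is a finite-dimensional affine space of semi-algebraic sections. For $e\leq m$, the space $E^{(e)}$ is an affine bundle over the space of $e$-element subsets of $\Theta$ lying over distinct points of $\PP^r-\{o\}$. Its fibres have real codimension $2ne$ in $E$, so
\[
\dim_\RR E^{(e)}\leq\dim_\RR E-(n-2r)e.
\]
Taking $e=1$ and $E=V$ shows that $V^\Theta$ is connected. Taking $e=m$, Lemma \ref{l:trunc} shows that $H_j(E^\Theta)\to H_c^{\dim_\RR E-j}(E,\cT_m)$ is an isomorphism in the stated range. The same argument applies to $V^\circ$, which deals with the right hand map.

Tensor the Gysin map of $V\subset E$ with $\cT_m$. On each layer we get the Gysin map of an affine sub-bundle, which is an isomorphism on compactly supported cohomology. Hence $H_j(V^\Theta)\to H_j(E^\Theta)$ is an isomorphism in the same range. Finally, $\cS^\Theta$ is open in a Banach affine space in which the semi-algebraic sections are dense, by Stone--Weierstrass. Its homology is therefore the direct limit of the groups $H_j(E^\Theta)$.
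\end{proof}

\begin{proof}[Proof of Proposition \ref{p:major}]
We work over $V^\circ$. If $g(z)\in\Theta$, then $c(g)$ does not vanish at $z$. To a point $(g,\tau)\in\cR_m$ we may therefore attach the functional
\[
\alpha(y)=\int\frac{y(z)}{c(g)(z)}\,d\tau(z)\qquad(y\in B).
\]
By Lemma \ref{l:denom} it lies in $A$, and its denominator is the support of $\tau$ together with $o$. This defines a continuous map $\cR_m\to V^\circ\times\PP A$ over $V^\circ$. Since $\alpha(c(g))=1$, the pullback of $\cJ$ is the constant sheaf. We obtain a map $\cP_A\to Rp_{m*}\ZZ$, and hence a map $\cK_A\to\cT_m$ compatible with the maps to $\ZZ$.

We claim that the fibre of $\RG(V^\circ,\cK_A)\to\RG(V^\circ,\cT_m)$ is $\mu$-small. Our map respects the filtration by length and the projections to the Hilbert schemes. So we may again work one denominator $Y$ at a time. Its contribution to the fibre of $\cP_A\to Rp_{m*}\ZZ$ is the pullback of a complex $\cC_Y$ on $J_Y$, with stalks in degrees at most $2\dim L_Y$. Let us show that
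\begin{equation}\label{eq:zero}
\RG(J_Y,\cC_Y)=0.
\end{equation}

If $Y$ is not reduced, then no measure has denominator $Y$. Thus $\cC_Y=\cP_Y^\circ$, and \eqref{eq:zero} is Lemma \ref{l:nonred}. Suppose that $Y=S\sqcup\{o\}$ is reduced. Let $S'\subset S$ and $Y'=S'\sqcup\{o\}$, and let $U_{Y'}\subset J_Y$ be the open set of sections missing $\Theta$ over $S'$. The measures supported on $S'\cap g^{-1}(\Theta)$ form a closed simplex, which is empty exactly when $g\in U_{Y'}$. Hence, by Lemma \ref{l:orth}, the denominators contained in $Y'$ together contribute the cone of the Gysin map $\cK_{L_{Y'}}\to\ZZ_{U_{Y'}}$. On $\RG(J_Y,-)$ this is the map on homology induced by $M_{Y'}\subset U_{Y'}$, which is a homotopy equivalence by Lemma \ref{l:retract}. Induction on $\#S'$ now gives \eqref{eq:zero}.

If $r=1$, Lemma \ref{l:equi} shows that the fibre in our claim is zero. If $r\geq2$, the denominators with $\dim L_Y=l$ form a constructible set of dimension at most $\dim A-l$. By Lemma \ref{l:equi} the fibre is $x$-small, with
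\[
x=(2n-2r+1)m-2\dim A-O(1)\geq\sigma m-O(1).
\]
This proves the claim. Together with Lemma \ref{l:vass} it gives the required isomorphisms, and the connectedness of $\Hom_{d,P}(\CC^r,X)$.

Next we identify the map from $H_c^{2D-j}(M)$. The closed set $M$ is disjoint from the support $V^\circ-V^\Theta$ of $Rp_{m*}\ZZ$. Hence the Gysin map $\cK_{B^*}\to\ZZ$ has a unique lift to $\cT_m$, so that the lifts through $\cK_A$ and through $\ZZ_{V^\Theta}$ agree. The map $\cK_{B^*}\to\ZZ_{V^\Theta}$ induces cap product with $[M]$ followed by pushforward to $V^\Theta$, as required.

Finally, let $r=1$. Then $\cS^\Theta$ consists of the continuous maps $g:\CC\to\CC^n-\Gamma_1$ with $g(T)=PT^d+o(|T|^d)$. A neighbourhood of $(o,P)$ in $\EE$ misses $\Theta$. So linear interpolation near $o$ deforms any compact family of such maps into one that agrees with $PT^d$ outside a large disc. Thus $\cS^\Theta$ is weakly equivalent to a space of maps from a disc to the simply connected space $\CC^n-\Gamma_1\simeq X$, with fixed boundary values, and hence to $\Omega^2X$. The same argument applies with the error term $O(|T|^{d-1})$ used in \cite[\S7]{BS}, so the inclusion of that mapping space in ours is a weak equivalence.
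\end{proof}

\end{document}
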